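\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\diff}{\mathop{}\!\mathrm{d}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\sfK}{\mathsf{K}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[The censored Burge correspondence and hard edge universality]{The censored Burge correspondence \\ and hard edge universality in last passage percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

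\begin{abstract}
We study the shortest rows of the Robinson-Schensted-Knuth shape of a square matrix with general i.i.d.\ non-negative entries.
We prove that they converge to the Bessel point process if and only if the distribution function of the entries is regularly varying of index one at zero.
When the entries have a smooth positive density at zero, we show that the $k$ shortest rows of an $n\times n$ matrix obey sine kernel statistics for $1\ll k\ll n^{4/11}$, and that their spacings follow the Gaudin-Mehta law for $1\ll k\ll n^{2/5}$.
Our main tool is a censored version of the Burge correspondence, which reads each entry only up to a predictable threshold.
It yields an exact formula for the relative entropy between a general model and the exponential one.
As a consequence, we find that the short rows of the two growth diagrams are asymptotically indistinguishable for $k\ll n^{4/11}$ and, generically, asymptotically singular for $k\gg n^{4/11}$.
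No moment assumption is needed.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{sec:intro}

\subsection{Background}

The Robinson-Schensted-Knuth (RSK) correspondence~\cite{Knu70} and the Burge correspondence~\cite{Bur74} associate a partition, called the \emph{shape}, with any matrix of non-negative integers.
By Greene's theorem~\cite{Gre74}, the rows of the shape are increments of last passage times, and in this form they make sense for real entries.

Let $(w_{i,j})_{(i,j)\in\N^2}$ be a field of non-negative weights.
For $m,n\geq 1$ and $0\leq r\leq t:=m\wedge n$, let $G^{m,n}_r$ be the maximal total weight of $r$ disjoint lattice paths with steps $(-1,0)$ and $(0,1)$, going from $(m,1),\dots,(m,r)$ to $(1,n-r+1),\dots,(1,n)$.
We list the rows of the \emph{Burge shape} $x^{m,n}$ starting from the shortest one:
\begin{equation}
\label{eq:shape}
x^{m,n}_l := G^{m,n}_{t-l+1}-G^{m,n}_{t-l}\, , \qquad\qquad 0\leq x^{m,n}_1\leq \dots\leq x^{m,n}_t \, .
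\end{equation}
The longest row $x^{m,n}_t$ is the usual last passage time across the rectangle.
The RSK shape of a matrix is the Burge shape of the matrix turned upside down, so the two have the same law when the weights are i.i.d.

If the weights are standard exponential, $x^{m,n}$ is distributed as the spectrum of a complex Wishart matrix, i.e.\ as the \emph{Laguerre unitary ensemble}~\cite{Joh00,Dou03}.
The shape of a large square matrix then displays the three classical local limits of random matrix theory: the Airy process for the longest rows, the sine process in the bulk, and the Bessel process for the shortest rows, at the so-called \emph{hard edge}~\cite{For93}.
For Wishart matrices these limits do not rely on the entries being Gaussian; at the hard edge this is a theorem of Tao and Vu~\cite{TV10}.

The corresponding \emph{universality problem} in last passage percolation asks which of these limits persist for general i.i.d.\ weights.
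Baik and Suidan~\cite{BS05} and Bodineau and Martin~\cite{BM05} obtained Tracy-Widom fluctuations in thin rectangles, the latter authors for $n\times n^{a}$ matrices with $a<3/7$ and weights with all moments.
Their arguments approximate the partial sums along each long row by a Brownian motion, and do not apply to squares.
There has been recent progress for general weights at the level of the law of large numbers~\cite{BSV26,JRS26}.
However, for square matrices outside the exactly solvable families, we know of no earlier result that identifies the local statistics of the rows with those of a random matrix, in any of the three regimes.

\subsection{Contributions of this work}

In this work we solve the universality problem at the hard edge, and in a mesoscopic part of the bulk next to it.
Let $F$ be the distribution function of the weights.
Theorem~\ref{thm:Bessel} states that the shortest rows of $x^{n,n+d}$, suitably rescaled, converge to the Bessel process with parameter $d$ for all $d\geq 0$ if and only if $F$ is regularly varying of index one at zero.
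Thus, the domain of attraction is determined by the small weights alone, and moments play no role.

Most of our work concerns rows whose index grows with $n$.
Suppose that the weights have a density $f(y)=1+O(y)$ near zero, as is the case for the uniform distribution on $[0,1]$.
About $2k/\pi$ rows of $x^{n,n}$ are shorter than
\begin{equation}
\label{eq:level}
M := k^2/n \, .
\end{equation}
We record these short rows simultaneously for all the submatrices anchored at $(1,1)$, by means of the \emph{censored growth diagram}
\begin{equation}
\label{eq:diagram}
\Lambda^M_n := \big(x^{i,j}_l\wedge M \colon 1\leq i,j\leq n, \; 1\leq l\leq i\wedge j\big) \, .
\end{equation}
Let $\Delta_n(k)$ be the total variation distance between the law of $\Lambda^M_n$ and its law under standard exponential weights.
In Theorem~\ref{thm:TV} we prove that
\[
\Delta_n(k)\leq C\, k^{11/4}/n \, ,
\]
and that $\Delta_n(k)\to 1$ for $k\gg n^{4/11}$, provided that $f$ is differentiable at zero and $f'(0)\neq -1$.
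The exponent $4/11$ is therefore sharp.
Below this scale we deduce convergence to the sine process (Corollary~\ref{cor:sine}).
We also show that the spacings between the $k$ shortest rows follow the Gaudin-Mehta law up to $k\ll n^{2/5}$ (Theorem~\ref{thm:spacings}).
In particular, random matrix statistics persist in a range where the two growth diagrams can already be told apart.

Our approach is based on the local rule of the Burge correspondence~\cite{vL05,Kra06}, in the form given by Bisi, O'Connell, and Zygouras~\cite{BOZ21}, and on its volume preserving property.
In this rule, a new weight enters the shape at the shortest row and is carried towards the longer ones.
It is known that the shortest rows therefore evolve autonomously, and this underlies their interpretation in terms of queues and stores~\cite{OCo03,DMO05}.
We show that the censored diagram depends on $w_{i,j}$ only through $w_{i,j}\wedge\theta_{i,j}$, for a threshold $\theta_{i,j}$ determined by the earlier weights, and that nothing is lost in the process (Theorem~\ref{thm:bijection}).
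Comparing two weight distributions then becomes a question about censored observations, to which the classical entropy and Hellinger methods~\cite{JS03,KL99} apply.

The exponent can be understood as follows.
For exponential weights, volume preservation shows that $\theta_{i,j}$ is essentially the maximum of a random walk with $k$ nearly centered steps of size $k/n$.
It is thus of order $k^{3/2}/n$, much smaller than $M$, for about $nk$ boxes close to the diagonal.
Each of these boxes contributes $\theta_{i,j}^3$ to the relative entropy, for a total of order $k^{11/2}/n^2$.

We do not obtain any result on the longest rows, nor on the bulk at macroscopic distance from the hard edge.
Moreover, the sharpness of $4/11$ refers to the whole diagram~\eqref{eq:diagram}, and we do not claim that the range of validity of the sine kernel for a single shape is optimal.

\vskip 2mm
\noindent
{\bfseries Organization of the article.}
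In Section~\ref{sec:Burge} we recall the local rule of the Burge correspondence and its consequences for exponential weights.
In Section~\ref{sec:censored} we construct the censored correspondence.
Section~\ref{sec:thresholds} contains upper and lower bounds on the thresholds.
In Section~\ref{sec:Bessel} we characterize the domain of attraction of the Bessel process.
In Section~\ref{sec:bulk} we prove the total variation estimates and the bulk limits.
Some estimates on Laguerre functions are proved in Appendix~\ref{app:Laguerre}.

\section{The Burge correspondence and the Laguerre ensemble}
\label{sec:Burge}

In this section we fix our notation and collect the known facts that we will need.
Throughout, $c$ and $C$ are positive constants that may change from line to line.
They are absolute up to Section~\ref{sec:thresholds}, and may depend on $F$ afterwards.

\vskip 2mm
\noindent
{\bfseries The local rule.}
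Given a box $(i,j)\in\N^2$, we set $t:=i\wedge j$, $d:=|i-j|$, and
\[
\kappa:=x^{i-1,j-1}\, ,\qquad \mu:=x^{i-1,j}\, ,\qquad \nu:=x^{i,j-1}\, ,\qquad \rho:=x^{i,j} \, ,
\]
where a shape with a zero superscript is empty.
Then $\kappa$ has $t-1$ entries and $\rho$ has $t$ entries.
Whenever $\mu$ or $\nu$ has only $t-1$ entries, we prepend a zero to it, so that both have $t$.
Define
\[
a_l:=\mu_l\vee\nu_l \quad (1\leq l\leq t)\, ,\qquad
b_l:=\mu_{l+1}\wedge\nu_{l+1}\quad (1\leq l<t)\, ,\qquad
\kappa_t:=b_t:=\infty \, .
\]
Notice that $b_l\leq a_{l+1}$ for $l<t$.

\begin{proposition}[\cite{vL05,Kra06,BOZ21}]
\label{prop:rule}
Both $\kappa_l$ and $\rho_l$ lie between $a_l$ and $b_l$.
Moreover, starting from $c_1:=w_{i,j}$, we have that
\begin{equation}
\label{eq:rule}
\rho_l=(a_l+c_l)\wedge\kappa_l \quad (l\leq t)\, ,\qquad\quad
c_{l+1}=c_l-(\rho_l-a_l)+(b_l-\kappa_l)\quad (l<t) \, .
\end{equation}
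\end{proposition}

Recursion~\eqref{eq:rule} is the composition of local maps described in~\cite[Section~2]{BOZ21}, and its agreement with~\eqref{eq:shape} is the tropical limit of~\cite[Proposition~4.2]{BOZ21}.
The variable $c_l$ acts as the carrier of a box-ball system~\cite{TM97}; see~\cite{IMSS26} for further links between such systems and column insertion.

We will use three simple consequences of~\eqref{eq:shape} and Proposition~\ref{prop:rule}.
First, $t-l$ disjoint paths leave exactly $l(l+d)$ boxes of the rectangle uncovered.
Hence, for a certain family $\mathcal{S}_l$ of sets of $l(l+d)$ boxes,
\begin{equation}
\label{eq:complement}
x^{i,j}_1+\dots+x^{i,j}_l=\min_{S\in\mathcal{S}_l}\sum_{z\in S}w_z \, .
\end{equation}
In particular, the sum $|x^{i,j}|$ of all the rows is the total weight of the rectangle.
Second, $a_1=0$ when $i=j$, so that~\eqref{eq:rule} gives
\begin{equation}
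\label{eq:min}
x^{n,n}_1=w_{1,1}\wedge\dots\wedge w_{n,n} \, .
\end{equation}
Third, let $N^{i,j}(M)$ be the number of entries of $x^{i,j}$ that are smaller than $M$.
By the interlacing in Proposition~\ref{prop:rule}, this number changes by at most one when $i$ or $j$ changes by one:
\begin{equation}
\label{eq:counts}
\big|N^{i,j}(M)-N^{i',j'}(M)\big|\leq |i-i'|+|j-j'| \, .
\end{equation}

\vskip 2mm
\noindent
{\bfseries Volume preservation.}
Let $D\subset\N^2$ be a Young diagram.
For the last box $(i,j)$ of each diagonal of $D$, write the entries of $x^{i,j}$ along that diagonal in increasing order.
This defines the Burge correspondence on $D$.
The next statement is the piecewise linear analog of~\cite[Theorem~4.5]{BOZ21}, and we include its short proof.

\begin{proposition}
\label{prop:volume}
The Burge correspondence is a volume preserving bijection from $[0,\infty)^D$ onto the convex cone of non-negative arrays on $D$ that weakly increase along rows and columns.
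\end{proposition}

\begin{proof}
Fix $\mu$ and $\nu$.
In the variables $u=\kappa_l-a_l$, $u'=\rho_l-a_l$, and $g=b_l-a_l$, the $l$-th step of~\eqref{eq:rule}, $l<t$, reads as
\[
(u,c)\longmapsto (u',c')=
\begin{cases}
(u,\, c+g-2u) &\text{if } c\geq u \, ,\\
(c,\, g-u) &\text{if } c<u \, .
\end{cases}
\]
The two branches have Jacobian $\pm1$, and their images in $[0,g]\times[0,\infty)$ are $\{u'+c'\geq g\}$ and $\{u'+c'<g\}$ respectively.
The last step is the translation $\rho_t=a_t+c_t$.
Therefore, $(\kappa,w_{i,j})\mapsto\rho$ is a volume preserving bijection from $\prod_{l<t}[a_l,b_l]\times[0,\infty)$ onto $\prod_{l<t}[a_l,b_l]\times[a_t,\infty)$.
The claim follows by adding the boxes of $D$ one at a time.
\end{proof}

\vskip 2mm
\noindent
{\bfseries Exponential weights.}
We denote by $\Q$ the law of i.i.d.\ standard exponential weights.

\begin{corollary}
\label{cor:Gibbs}
Let $t\geq 2$.
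Under $\Q$, the pair $(\mu,\nu)$ has a log-concave distribution.
Conditionally on it, $\kappa_1,\dots,\kappa_{t-1}$ are independent and $\kappa_l$ has density proportional to $\e^{y}$ on $[a_l,b_l]$.
\end{corollary}

\begin{proof}
Apply Proposition~\ref{prop:volume} to the $i\times j$ rectangle deprived of the box $(i,j)$.
The total weight of this diagram is $|\mu|+|\nu|-|\kappa|$, so the output has density $\e^{|\kappa|-|\mu|-|\nu|}$ on a convex cone.
The only constraints that involve $\kappa$ are $a_l\leq\kappa_l\leq b_l$, and marginals of log-concave distributions are log-concave~\cite{Pre73}.
\end{proof}

Under $\Q$, the shape $x^{i,j}$ has density proportional to $\prod_{l<l'}(x_{l'}-x_l)^2\prod_l x_l^d\e^{-x_l}$~\cite{Joh00,Dou03}.
Equivalently, it is the determinantal point process with kernel
\[
\sfK_{t,d}(x,y):=\sum_{s=0}^{t-1}\phi^d_s(x)\phi^d_s(y)\, ,\qquad\quad
\phi^d_s(x):=\sqrt{\frac{s!}{(s+d)!}}\; x^{d/2}\e^{-x/2}L^d_s(x) \, ,
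\]
where $L^d_s$ is the Laguerre polynomial.
Consequently, $N=N^{i,j}(M)$ is distributed as a sum of independent Bernoulli variables~\cite[Theorem~4.5.3]{HKPV09}, so that
\begin{equation}
\label{eq:Bernoulli}
\operatorname{Var}_\Q N\leq \E_\Q N \qquad\text{and}\qquad \Q(N\geq K)\leq (\E_\Q N)^K/K! \quad\text{for } K\in\N \, .
\end{equation}

For square matrices it is convenient to use the \textbf{unfolded rows}
\begin{equation}
\label{eq:unfolded}
\xi_l:=\frac{2}{\pi}\sqrt{n\,x^{n,n}_l} \, .
\end{equation}
Under $\Q$, they form a determinantal process with kernel
\[
\widehat{\sfK}_n(\xi,\eta):=\frac{\pi^2\sqrt{\xi\eta}}{2n}\,\sfK_{n,0}\Big(\frac{\pi^2\xi^2}{4n},\frac{\pi^2\eta^2}{4n}\Big) \, .
\]
The proof of the following estimates is postponed to the appendix.

\begin{proposition}
\label{prop:Laguerre}
For all $t\geq1$, $d\geq 0$, and $M>0$, we have that
\begin{align}
\label{eq:mass}
\int_0^M\phi^d_{t-1}(x)^2\diff x&\leq 2\sqrt{M/t} \, ,\\
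\label{eq:far}
\int_0^M \sfK_{t,d}(x,x)\diff x&\leq \frac{\big(M(t+d)\big)^{d+1}}{((d+1)!)^2} \, .
\end{align}
Moreover, uniformly in $n\geq 1$ and $0\leq\xi,\eta\leq\frac{2}{\pi}\sqrt n$,
\begin{equation}
\label{eq:sine}
\widehat{\sfK}_n(\xi,\eta)=\frac{\sin\pi(\xi-\eta)}{\pi(\xi-\eta)}+O\big((1+\xi\wedge\eta)^{-1/2}\big) \, .
\end{equation}
\end{proposition}

Summing~\eqref{eq:mass} over $t$ and integrating~\eqref{eq:sine} along the diagonal, we obtain for $M\leq1$:
\begin{equation}
\label{eq:means}
\E_\Q N^{i,j}(M)\leq 4\sqrt{Mt}\, ,\qquad\quad
\E_\Q N^{n,n}(M)=\frac2\pi\sqrt{Mn}+O\big((Mn)^{1/4}\big) \, .
\end{equation}

\section{The censored Burge correspondence}
\label{sec:censored}

In this section, which is entirely deterministic, we determine what the short rows of the growth diagram retain of the weights.

Fix a level $M>0$ and write $\bar y:=y\wedge M$ for $y\in[0,\infty]$, and entrywise for shapes.
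For a box $(i,j)$ and $1\leq l\leq t$, set
\[
u_l:=\bar\kappa_l-\bar a_l\, ,\qquad v_l:=\bar b_l-\bar\kappa_l\, ,\qquad
S_l:=\sum_{s\leq l}u_s-\sum_{s<l}v_s \, .
\]
We define the \textbf{threshold} of the box to be
\begin{equation}
\label{eq:threshold}
\theta=\theta_{i,j}:=\max_{1\leq l\leq t}S_l \, .
\end{equation}
It is a function of $\bar\kappa$, $\bar\mu$, and $\bar\nu$.
As the intervals $[\bar a_l,\bar b_l]\subseteq[0,M]$ have disjoint interiors, we have that $0\leq\theta\leq M$.
We denote by $q$ the first index such that $b_q>M$, so that $u_l=v_l=0$ for $l>q$.
Finally, we define the \textbf{deficit} of a shape $x$ by
\[
\Phi_M(x):=\sum_l (M-x_l)^+ \, .
\]

\begin{proposition}
\label{prop:censoredRule}
The censored shape $\bar\rho$ is a function of $\bar\kappa$, $\bar\mu$, $\bar\nu$, and $w_{i,j}\wedge\theta$.
Moreover,
\begin{equation}
\label{eq:deficit}
\Phi_M(\rho)-\Phi_M(\kappa)=(\theta-w_{i,j})^+ \, .
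\end{equation}
\end{proposition}

\begin{proof}
Write $w=w_{i,j}$, and run the recursion~\eqref{eq:rule} on the censored data.
Namely, set $c'_1:=w$ and
\[
\rho'_l:=(\bar a_l+c'_l)\wedge\bar\kappa_l=\bar\kappa_l-(u_l-c'_l)^+\, ,\qquad\quad c'_{l+1}:=(c'_l-u_l)^++v_l \, .
\]
We first check that $\rho'=\bar\rho$.
For $l<q$, none of $a_l,\kappa_l,b_l$ exceeds $M$, hence $\rho'_l=\rho_l=\bar\rho_l$ and $c'_{l+1}=c_{l+1}$.
For $l=q$, we have that
\[
\bar\rho_q=(a_q+c_q)\wedge\kappa_q\wedge M=(\bar a_q+c_q)\wedge\bar\kappa_q=\rho'_q \, .
\]
For $l>q$, we have that $a_l>M$, hence $\rho'_l=M=\bar\rho_l$.

Set now $D_l:=\sum_{s\leq l}(u_s-c'_s)^+$.
From $(c'_s-u_s)^+=c'_s-u_s+(u_s-c'_s)^+$ we obtain $u_l-c'_l=S_l-w-D_{l-1}$.
This gives the Lindley recursion $D_l=D_{l-1}\vee(S_l-w)$, whose solution is
\[
D_l=\Big(\max_{s\leq l}S_s-w\Big)^+ \, .
\]
These numbers do not change if $w$ is replaced with $w\wedge\theta$.
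Since $\bar\rho_l=\bar\kappa_l-(D_l-D_{l-1})$, the first claim follows.
Summing over $l$ and recalling that $\bar\kappa_t=M$, we obtain $\Phi_M(\rho)-\Phi_M(\kappa)=D_t$, which is~\eqref{eq:deficit}.
\end{proof}

From now on, we order the boxes of a rectangle lexicographically and call
\[
Y_{i,j}:=w_{i,j}\wedge\theta_{i,j}
\]
the \textbf{censored weights}.

\begin{theorem}
\label{thm:bijection}
On any rectangle $\{1,\dots,m\}\times\{1,\dots,n\}$, the censored shapes $(\bar x^{i,j})$ and the censored weights $(Y_{i,j})$ are functions of each other.
Each threshold $\theta_{i,j}$ is a function of the censored weights of the earlier boxes.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:censoredRule} and induction on the boxes, $\bar x^{i,j}$ is a function of the censored weights up to $(i,j)$.
The threshold $\theta_{i,j}$ only involves the censored shapes of earlier boxes.
Conversely, \eqref{eq:deficit} gives $Y_{i,j}=\theta_{i,j}-\Phi_M(\bar x^{i,j})+\Phi_M(\bar x^{i-1,j-1})$, and the right-hand side is a function of the censored shapes.
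\end{proof}

Let us record two consequences, making the dependence on the weights explicit in the first one.
Since all the thresholds are at most $M$, induction on the boxes shows that
\begin{equation}
\label{eq:truncation}
x^{i,j}_l(w)\wedge M=x^{i,j}_l(w\wedge M)\wedge M \, .
\end{equation}
Furthermore, summing~\eqref{eq:deficit} along the diagonals of the $n\times n$ square yields
\begin{equation}
\label{eq:telescope}
\sum_{i,j=1}^n(\theta_{i,j}-w_{i,j})^+=\sum_{i\vee j=n}\Phi_M(x^{i,j}) \, .
\end{equation}

\section{Properties of the thresholds}
\label{sec:thresholds}

In this section the weights are standard exponential, and $\E$ stands for $\E_\Q$.
We show that the threshold of a box close to the diagonal is of order $M^{3/4}t^{-1/4}$.
The second moment is accessible through~\eqref{eq:deficit}, and we will reach the higher ones by log-concavity.

Set $g_l:=b_l-a_l$ for $l<t$ and $\Gamma:=\sum_{l\leq t}(\bar b_l-\bar a_l)^2$, so that $\Gamma\leq M^2$.

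\begin{proposition}
\label{prop:walk}
For every box and every $M\leq1$, we have that
\begin{equation}
\label{eq:walk}
\E[\theta^4\mid\mu,\nu]\leq C\,\Gamma^2 \qquad\text{and}\qquad
\E\sum_{l<q}g_l^2\leq 36\,M^{3/2}t^{-1/2} \, .
\end{equation}
\end{proposition}

\begin{proof}
Condition on $(\mu,\nu)$, which determines $q$, and set $X_l:=u_l-v_l=2\kappa_l-a_l-b_l$ for $l<q$.
By Corollary~\ref{cor:Gibbs}, these variables are independent, and $X_l$ has density proportional to $\e^{y/2}$ on $[-g_l,g_l]$.
In particular, its mean lies in $[0,g_l^2/2]$, and it stochastically dominates the uniform distribution on the same interval.
We have that $S_l=X_1+\dots+X_{l-1}+u_l$ for $l\leq q$, and $S_l\leq S_q$ for $l>q$.

Each $u_l$ is at most $\Gamma^{1/2}$, and the sum of the means of the $X_l$'s is at most $\Gamma\leq\Gamma^{1/2}$.
The first inequality of~\eqref{eq:walk} then follows from Doob's $L^4$ inequality, applied to the partial sums of the centered $X_l$'s.

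On the other hand, $\theta\geq(X_1+\dots+X_{q-1})^+$.
Comparing with independent uniform variables, whose sum is symmetric, we obtain
\begin{equation}
\label{eq:lowerWalk}
\E[\theta^2\mid\mu,\nu]\geq\frac16\sum_{l<q}g_l^2 \, .
\end{equation}
Since $w_{i,j}$ is independent of $\theta$ and $\theta\leq 1$,
\begin{equation}
\label{eq:compensator}
\E\big[(\theta-w_{i,j})^+\mid\theta\big]=\theta-1+\e^{-\theta}\in\big[\theta^2/3,\;\theta^2/2\big] \, .
\end{equation}
The one-point intensities of $\rho$ and $\kappa$ differ by $(\phi^d_{t-1})^2$.
Hence, by~\eqref{eq:deficit} and~\eqref{eq:mass},
\[
\frac13\E\,\theta^2\leq\E\,\Phi_M(\rho)-\E\,\Phi_M(\kappa)=\int_0^M(M-x)\,\phi^d_{t-1}(x)^2\diff x\leq 2M^{3/2}t^{-1/2} \, .
\]
Together with~\eqref{eq:lowerWalk}, this proves the second inequality.
\end{proof}

\begin{proposition}
\label{prop:fourth}
There exists $M_0\in(0,1/100]$ such that, for all $M\leq M_0$ and every box with $r:=\sqrt{Mt}\geq1$ and $d\leq 10r$, we have that $\E\,\theta^4\leq CM^4/r^2$.
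\end{proposition}

\begin{proof}
Let $B\geq100$ be a constant to be chosen below, and let $M_0:=1/B$.
Set $K:=\lceil30r\rceil$ and $\Gamma_K:=\sum_{l\leq K}g_l^2$.
Notice that $K+1+d\leq42r<t$, because $t=r^2/M\geq 100r$.

If $\kappa_K\geq M$, then $\bar b_l=\bar a_l$ for all $l>K$, and thus $\Gamma\leq\Gamma_K$.
By~\eqref{eq:Bernoulli} and~\eqref{eq:means}, the complementary event has probability at most $(4\e r/K)^K\leq\e^{-30r}$.
By Proposition~\ref{prop:walk}, it follows that
\begin{equation}
\label{eq:fourth1}
\E\,\theta^4\leq C\,\E\,\Gamma_K^2+CM^4\e^{-30r} \, .
\end{equation}

Each $g_l$ is a concave function of $(\mu,\nu)$, and is almost surely positive.
By Corollary~\ref{cor:Gibbs} and Pr\'ekopa's theorem~\cite{Pre73}, the function $y\mapsto\Q(g_l>y)$ is log-concave.
It equals $1$ at $y=0$ and is at most $1/4$ at $y=2\|g_l\|_2$, so that $\Q(g_l>2y\|g_l\|_2)\leq4^{-y}$ for $y\geq1$.
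Therefore, $\|g_l\|_4^2\leq C_1\|g_l\|_2^2$ for an absolute constant $C_1$, and Minkowski's inequality gives
\begin{equation}
\label{eq:fourth2}
\|\Gamma_K\|_2\leq C_1\,\E\,\Gamma_K \, .
\end{equation}

To bound the latter expectation, consider the event $A:=\{b_K>BM\}$.
On $A$ we have that $\rho_{K+1}>BM$, hence $N^{t,t}(BM)\leq K+d\leq 42r$ by~\eqref{eq:counts}.
Since $BM\leq 1$, by~\eqref{eq:means} the mean of $N^{t,t}(BM)$ is at least $\sqrt B\,r/2$ when $B$ is large.
Using~\eqref{eq:Bernoulli} and Chebyshev's inequality, we can thus fix $B$ in such a way that $\Q(A)\leq(2C_1)^{-2}$.
The Cauchy-Schwarz inequality and~\eqref{eq:fourth2} then give $\E[\Gamma_K;A]\leq\frac12\E\,\Gamma_K$.
Outside $A$, the index $q$ associated with the level $BM$ is larger than $K$.
Applying the second inequality of~\eqref{eq:walk} at that level, we conclude that
\[
\E\,\Gamma_K\leq2\,\E[\Gamma_K;A^{\mathrm c}]\leq72\,(BM)^{3/2}t^{-1/2}=CM^2/r \, .
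\]
The claim follows from~\eqref{eq:fourth1} and~\eqref{eq:fourth2}.
\end{proof}

We now sum over the $n\times n$ square.
For $p\in\{1,2,3\}$, define
\[
V_p:=\sum_{i,j=1}^n\theta_{i,j}^p \, ,
\]
and recall from~\eqref{eq:level} that $k=\sqrt{Mn}$.

\begin{theorem}
\label{thm:sums}
If $M\leq M_0$ and $k\geq1$, then
\begin{equation}
\label{eq:sums}
\E\,V_1\leq Ck^{5/2}\, ,\qquad\E\,V_2\leq CMk^2\, ,\qquad\E\,V_3\leq CM^2k^{3/2} \, .
\end{equation}
Moreover, along any sequence with $M\leq M_0$ and $k\to\infty$, we have for all $\epsilon>0$ that
\begin{equation}
\label{eq:sumsLower}
\limsup\,\Q\big(V_3<\epsilon^3M^2k^{3/2}\big)\leq C\epsilon \, .
\end{equation}
\end{theorem}

\begin{proof}
Fix $t$ and set $r=\sqrt{Mt}$.
There are at most two boxes for each value of $d$.
Suppose first that $d>10r$.
Then $a_1$ is the shortest row of a shape with parameters $(t,d-1)$, and $\theta=0$ unless $a_1<M$.
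By~\eqref{eq:far} and $M\leq1/100$,
\[
\Q(\theta>0)\leq\left(\frac{\e^2M(t+d)}{d^2}\right)^{d}\leq\left(\frac{\e^2}{50}\right)^d\leq\e^{-d} \, .
\]
These boxes thus contribute at most $CM^p\e^{-10r}$ to $\E\,V_p$.
For the boxes with $d\leq10r$, we use $\theta\leq M$ if $r<1$, and $\E\,\theta^p\leq CM^pr^{-p/2}$, which follows from Proposition~\ref{prop:fourth}, if $r\geq 1$.
Altogether,
\[
\E\,V_p\leq CM^p\sum_{t=1}^n\big(1+\sqrt{Mt}\big)^{1-p/2}\leq CM^p\,n\,k^{1-p/2}=CM^{p-1}k^{3-p/2} \, ,
\]
which is~\eqref{eq:sums}.

Let now $k\to\infty$.
By~\eqref{eq:Bernoulli} and~\eqref{eq:means}, we have that $N^{n,n}(M/2)\geq k/3$ with probability tending to one.
On this event, \eqref{eq:telescope} and~\eqref{eq:counts} give
\begin{equation}
\label{eq:bigDeficit}
\sum_{i,j=1}^n(\theta_{i,j}-w_{i,j})^+\geq\sum_{d=0}^{n-1}\Phi_M(x^{n-d,n})\geq\frac M2\sum_{d\geq0}\Big(\frac k3-d\Big)^+\geq\frac{Mk^2}{36} \, .
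\end{equation}
Let $I_{i,j}$ be the indicator that the sum of the squared thresholds up to and including $(i,j)$ is at most $\epsilon Mk^2$.
It only depends on the weights of earlier boxes.
Hence, as in~\eqref{eq:compensator},
\[
\E\sum_{i,j}I_{i,j}(\theta_{i,j}-w_{i,j})^+\leq\frac12\,\E\sum_{i,j}I_{i,j}\theta_{i,j}^2\leq\frac{\epsilon Mk^2}{2} \, .
\]
If $V_2\leq\epsilon Mk^2$, all the indicators equal one.
By~\eqref{eq:bigDeficit} and Markov's inequality, this happens with probability at most $18\epsilon+o(1)$.
By~\eqref{eq:sums}, we also have that $\Q(V_1>k^{5/2}/\epsilon)\leq C\epsilon$.
Outside these two events, $V_3\geq V_2^2/V_1\geq\epsilon^3M^2k^{3/2}$, as desired.
\end{proof}

\section{Universality at the hard edge}
\label{sec:Bessel}

In this section and the next one, $\P$ is the law of i.i.d.\ non-negative weights with distribution function $F$.
Here we characterize the distributions for which the shortest rows have the same limit as in the exponential case.

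The \textbf{Bessel process} with parameter $d$ is the determinantal process on $(0,\infty)$ with kernel
\[
\frac14\int_0^1J_d(\sqrt{ux})\,J_d(\sqrt{uy})\diff u \, ,
\]
where $J_d$ is the Bessel function of the first kind.
We denote its points by $\beta^d_1<\beta^d_2<\cdots$.
Under $\Q$ and for fixed $d\geq 0$, the sequence $(4n\,x^{n,n+d}_l)_{l\geq1}$ converges to $(\beta^d_l)_{l\geq1}$ in the sense of finite-dimensional distributions~\cite{For93,RR09}.

\begin{theorem}
\label{thm:Bessel}
The following statements are equivalent.
\begin{enumerate}
\item[(i)] $F$ is positive on $(0,\infty)$ and $F(sy)/F(y)\to s$ as $y\downarrow0$, for all $s>0$.
\item[(ii)] There exist $\epsilon_n>0$ such that, under $\P$ and for every $d\geq0$, the sequence $(4x^{n,n+d}_l/\epsilon_n)_{l\geq1}$ converges to $(\beta^d_l)_{l\geq1}$ in the sense of finite-dimensional distributions.
\end{enumerate}
In this case, one can take $\epsilon_n=\inf\{y\colon F(y)\geq1-\e^{-1/n}\}$.
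\end{theorem}

\begin{proof}
Assume~(i), and set $\psi(z):=\inf\{y\geq0\colon F(y)\geq1-\e^{-z}\}$ and $\epsilon_n:=\psi(1/n)$.
We may realize the weights as $w_{i,j}=\psi(e_{i,j})$, with $e_{i,j}$ independent and standard exponential.
As the inverse of a regularly varying function of index one, $\psi$ is regularly varying of index one at zero~\cite[Theorem~1.5.12]{BGT87}.
Therefore, the non-decreasing functions $\chi_n(z):=\psi(z/n)/\epsilon_n$ converge pointwise to the identity.
For any fixed $R>0$, it follows that
\[
\delta_n:=\sup_{z\geq0}\big|\chi_n(z)\wedge R-z\wedge R\big|\longrightarrow0 \, .
\]
Since $w/\epsilon_n=\chi_n(ne)$, the arrays $(w/\epsilon_n)\wedge R$ and $(ne)\wedge R$ differ by at most $\delta_n$ in every entry.
By~\eqref{eq:complement}, the row $x^{n,n+d}_l$ is a homogeneous function of the weights, with Lipschitz constant at most $2l(l+d)$ in the supremum norm.
Using~\eqref{eq:truncation} at level $R$, we deduce that
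\[
\Big|\big(x^{n,n+d}_l(w)/\epsilon_n\big)\wedge R-\big(n\,x^{n,n+d}_l(e)\big)\wedge R\Big|\leq2l(l+d)\,\delta_n \, .
\]
As $R$ is arbitrary, (ii) follows from the convergence in the exponential case.

Assume now~(ii).
By~\eqref{eq:min} under $\Q$, the variable $\beta^0_1/4$ is standard exponential.
By~\eqref{eq:min} under $\P$, we then have that $nF(\epsilon_ny)\to y$ for all $y>0$, and we conclude by the classical argument of extreme value theory.
Namely, $F(\epsilon_ny)\to0$ for all $y$, which forces $\epsilon_n\to0$.
Since $F(\epsilon_n)>0$ for large $n$, the function $F$ is positive on $(0,\infty)$.
For small $y$, let $n$ be the largest index such that $\epsilon_n>y$.
Then
\[
\frac{F(s\epsilon_{n+1})}{F(\epsilon_n)}\leq\frac{F(sy)}{F(y)}\leq\frac{F(s\epsilon_n)}{F(\epsilon_{n+1})} \, ,
\]
and both bounds tend to $s$ as $y\downarrow0$.
\end{proof}

\begin{remark}
By~\eqref{eq:complement}, adding a constant $y_0$ to all the weights adds $(2l-1+d)y_0$ to the $l$-th row.
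Up to this deterministic shift, our results therefore apply to any distribution that is bounded from below, with the lower endpoint of its support in place of zero.
\end{remark}

\section{Total variation and the sine kernel}
\label{sec:bulk}

In this section we let the number of rows grow with $n$.
We assume throughout that $F(0)=0$ and that $F$ is absolutely continuous in a neighborhood of zero, with density
\begin{equation}
\label{eq:hypothesis}
f(y)=1+O(y)\qquad\text{as } y\downarrow0 \, .
\end{equation}
Any other positive value of $f(0)$ can be reduced to this one by rescaling the weights.
Away from zero, $F$ is arbitrary.

Let $h:=f/(1-F)$ be the hazard rate.
We fix $M_1\leq M_0/2$ such that
\begin{equation}
\label{eq:hazard}
f\geq\tfrac12\, ,\qquad h\leq2\, ,\qquad|h(y)-1|\leq Cy\qquad\text{on }(0,M_1] \, .
\end{equation}
We write $\P^M_n$ and $\Q^M_n$ for the laws of the censored diagram $\Lambda^M_n$ under $\P$ and $\Q$, and $\mathrm{H}(\cdot\mid\cdot)$ for the relative entropy.

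\begin{proposition}
\label{prop:entropy}
For $M\leq M_1$, we have that
\begin{align}
\label{eq:entropyQ}
\mathrm{H}(\Q^M_n\mid\P^M_n)&=\E_\Q\sum_{i,j=1}^n\int_0^{\theta_{i,j}}(h-1-\log h)(y)\,\e^{-y}\diff y\leq C\,\E_\Q V_3 \, ,\\
\label{eq:entropyP}
\mathrm{H}(\P^M_n\mid\Q^M_n)&=\E_\P\sum_{i,j=1}^n\int_0^{\theta_{i,j}}(h\log h-h+1)(y)\,(1-F(y))\diff y\leq C\,\E_\P V_3 \, .
\end{align}
\end{proposition}

\begin{proof}
By Theorem~\ref{thm:bijection}, we may replace $\Lambda^M_n$ with the sequence of censored weights.
Given the earlier ones, $\theta=\theta_{i,j}$ is known and $w_{i,j}$ has its original distribution.
Under $\P$, the conditional law of $Y_{i,j}$ thus has density $f$ on $[0,\theta)$ and an atom of mass $1-F(\theta)$ at $\theta$, and similarly under $\Q$.
The logarithm of the density of the former law with respect to the latter is
\[
\mathbf{1}_{\{y<\theta\}}\log h(y)-\int_0^y(h(z)-1)\diff z \, ,\qquad 0\leq y\leq\theta \, .
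\]
Integrating it against either law and using the chain rule for the relative entropy, we obtain the two identities.
By~\eqref{eq:hazard}, both integrands are at most $Cy^2$.
\end{proof}

Recall that $\Delta_n(k)$ is the total variation distance between $\P^M_n$ and $\Q^M_n$ for $M=k^2/n$.
We can now prove the main theorem of this section.

\begin{theorem}
\label{thm:TV}
For all $n,k\geq1$, we have that
\begin{equation}
\label{eq:TV}
\Delta_n(k)\leq C\,k^{11/4}/n \, .
\end{equation}
If moreover $f(y)=1+\gamma y+o(y)$ with $\gamma\neq-1$, then $\Delta_n(k_n)\to1$ whenever $k_n/n^{4/11}\to\infty$.
\end{theorem}

\begin{proof}
If $M>M_1$, then $k^{11/4}/n>M_1$ and~\eqref{eq:TV} is trivial.
Otherwise, \eqref{eq:entropyQ} and~\eqref{eq:sums} give
\[
\mathrm{H}(\Q^M_n\mid\P^M_n)\leq CM^2k^{3/2}=Ck^{11/2}/n^2 \, ,
\]
and~\eqref{eq:TV} follows from Pinsker's inequality.

For the second claim, notice that $\Delta_n(k)$ is non-decreasing in $k$, as a censored diagram determines those at lower levels.
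We may then assume that $k_n\leq n^{2/5}$, so that $M\to0$.
Since $M^2k_n^{3/2}\to\infty$, it follows from~\eqref{eq:sumsLower} that $V_3\to\infty$ in $\Q$-probability.

We now use a Hellinger martingale, as in~\cite[Chapters~IV-V]{JS03}.
The affinity between the two conditional laws of a censored weight with threshold $\theta$ is
\[
\alpha(\theta):=\int_0^\theta\sqrt{f(y)\e^{-y}}\diff y+\sqrt{(1-F(\theta))\e^{-\theta}}\leq1-\frac12\int_0^\theta\big(\sqrt{f(y)}-\e^{-y/2}\big)^2\diff y \, .
\]
As $\sqrt{f(y)}-\e^{-y/2}=(\gamma+1)y/2+o(y)$, we have that $\alpha(\theta)\leq\e^{-c\theta^3}$ for all small $\theta$.
Let $\mathcal{L}_n$ be the density of $\P^M_n$ with respect to $\Q^M_n$.
Conditioning successively on the earlier boxes, we see that $Z_n:=\mathcal{L}_n^{1/2}/\prod_{i,j}\alpha(\theta_{i,j})$ has mean one under $\Q$.
Therefore, $\mathcal{L}_n^{1/2}\leq Z_n\e^{-cV_3}$ tends to zero in $\Q$-probability, and $\Delta_n(k_n)=\E_\Q(1-\mathcal{L}_n)^+\to1$.
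\end{proof}

Recall the unfolded rows $\xi_l$ from~\eqref{eq:unfolded}.
The \textbf{sine process} is the determinantal process on the real line with kernel $\sin\pi(\xi-\eta)/(\pi(\xi-\eta))$.

\begin{corollary}
\label{cor:sine}
If $s_n\to\infty$ and $s_n=o(n^{4/11})$, then under $\P$ the point process $\sum_l\delta_{\xi_l-s_n}$ converges in distribution to the sine process.
\end{corollary}

\begin{proof}
Under $\Q$, this follows from~\eqref{eq:sine}, since locally uniform convergence of the kernels implies convergence of the processes; see e.g.~\cite[Section~4.2]{AGZ10}.
The points $\xi_l<2s_n$ are determined by $\Lambda^M_n$ with $k=\pi s_n$, and $\Delta_n(\pi s_n)\to0$ by~\eqref{eq:TV}.
\end{proof}

We close by going beyond the scale $n^{4/11}$.
The \textbf{Gaudin-Mehta distribution function} $\mathcal{G}(s)$ is the expected number of points of the sine process in $[0,1)$ whose right neighbor is at distance at most $s$.
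We will use a concentration inequality of Pemantle and Peres~\cite[Theorem~3.5]{PP14}.
Consider a determinantal process with Hermitian kernel and a finite expected number $m$ of points, and a functional $T$ that changes by at most one when a point is added or removed.
Then, for all $y>0$,
\begin{equation}
\label{eq:PP}
\operatorname{Prob}\big(|T-\E T|\geq y\big)\leq5\exp\left(-\frac{y^2}{16(y+2m)}\right) \, .
\end{equation}

\begin{theorem}
\label{thm:spacings}
Let $\ell=\ell_n$ be integers such that $\ell\to\infty$ and $\ell=o(n^{2/5})$.
Then, for every $s>0$,
\[
\frac1\ell\,\#\{l\leq\ell\colon\xi_{l+1}-\xi_l\leq s\}\longrightarrow\mathcal{G}(s)\qquad\text{in $\P$-probability.}
\]
\end{theorem}

\begin{proof}
Set $k:=\pi\ell/2$, so that $\xi_l<\ell$ if and only if $x^{n,n}_l<M$, and $M\to0$.
Let $N$ be the number of points $\xi_l<\ell$, and let $T$ be the number of pairs of consecutive such points at distance at most $s$.
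Both are functions of $\Lambda^M_n$, and the cardinality in the statement differs from $T$ by at most $|N-\ell|+1$.
For fixed $\epsilon>0$, it thus suffices to show that $\P(A_n)\to0$, where
\[
A_n:=\big\{|N-\ell|>\epsilon\ell\big\}\cup\big\{|T-\mathcal{G}(s)\ell|>\epsilon\ell\big\} \, .
\]

We first estimate $\Q(A_n)$.
By~\eqref{eq:means}, $\E_\Q N/\ell\to1$.
Up to an error of one, $T$ is the sum over $0\leq a<\ell$ of the number $T_a$ of points in $[a,a+1)$ whose right neighbor is at distance at most $s$.
By~\eqref{eq:sine} and~\eqref{eq:Bernoulli}, the $T_a$'s have bounded second moments.
Furthermore, along any sequence $a\to\infty$ with $a<\ell$, the process seen from $a$ converges to the sine process, so that $\E_\Q T_a\to\mathcal{G}(s)$.
Hence, $\E_\Q T/\ell\to\mathcal{G}(s)$.
Adding a point changes $N$ and $T$ by at most two, and~\eqref{eq:PP} yields
\begin{equation}
\label{eq:rare}
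\Q(A_n)\leq10\,\e^{-c_\epsilon\ell}
\end{equation}
for some $c_\epsilon>0$ and all large $n$.

We next bound the relative entropy~\eqref{eq:entropyP}.
By~\eqref{eq:hazard}, we have that
\[
\E_\P\big[(\theta_{i,j}-w_{i,j})^+\mid\theta_{i,j}\big]=\int_0^{\theta_{i,j}}F(y)\diff y\geq\theta_{i,j}^2/4 \, .
\]
Using $V_3\leq MV_2$ and~\eqref{eq:telescope}, we obtain
\begin{equation}
\label{eq:V3P}
\E_\P V_3\leq4M\,\E_\P\sum_{i\vee j=n}\Phi_M(x^{i,j}) \, .
\end{equation}
Now, $\Phi_M(x)=\max_{l\geq0}(lM-x_1-\dots-x_l)$.
By~\eqref{eq:complement} and~\eqref{eq:truncation}, the deficit is therefore a non-increasing function of the array $w\wedge M$.
As $h\leq2$ on $(0,M]$, we can couple the weights with standard exponential ones $e_{i,j}$ in such a way that $w\wedge M\geq(e/2)\wedge M$.
It follows that
\[
\Phi_M\big(x^{i,j}(w)\big)\leq\Phi_M\big(x^{i,j}(e/2)\big)=\tfrac12\,\Phi_{2M}\big(x^{i,j}(e)\big) \, .
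\]
Applying~\eqref{eq:telescope}, \eqref{eq:compensator}, and~\eqref{eq:sums} under $\Q$ at level $2M$, we see that the expectation on the right-hand side of~\eqref{eq:V3P} is at most $CMk^2$.
Consequently,
\[
\mathrm{H}(\P^M_n\mid\Q^M_n)\leq CM^2k^2=Ck^6/n^2=o(\ell) \, .
\]
Finally, the entropy inequality~\cite[Appendix~1, Proposition~8.2]{KL99} and~\eqref{eq:rare} give
\[
\P(A_n)\leq\frac{\log2+\mathrm{H}(\P^M_n\mid\Q^M_n)}{\log(1+1/\Q(A_n))}\longrightarrow0 \, ,
\]
as required.
\end{proof}

\appendix

\section{Proof of Proposition~\ref{prop:Laguerre}}
\label{app:Laguerre}

We start with~\eqref{eq:mass}.
The functions $\phi_s=\phi^d_s$ are orthonormal on $(0,\infty)$ and satisfy
\[
x\phi_s=-\omega_s\phi_{s+1}+(2s+d+1)\phi_s-\omega_{s-1}\phi_{s-1}\, ,\qquad\omega_s:=\sqrt{(s+1)(s+1+d)} \, .
\]
Since $s+1\leq\omega_s\leq s+1+d/2$, any finite linear combination $g=\sum_sg_s\phi_s$ satisfies
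\[
\int_0^\infty xg(x)^2\diff x=\sum_s\omega_s(g_s-g_{s+1})^2+\sum_s(2s+d+1-\omega_s-\omega_{s-1})g_s^2\geq t\sum_{s\geq t-1}(g_s-g_{s+1})^2 \, .
\]
By the Cauchy-Schwarz inequality, we deduce that
\[
g_{t-1}^2=\sum_{s\geq t-1}(g_s-g_{s+1})(g_s+g_{s+1})\leq2\|g\|_2\left(\frac1t\int_0^\infty xg(x)^2\diff x\right)^{1/2} \, .
\]
Finite combinations are dense in $L^2((1+x)\diff x)$, so the bound on $g_{t-1}^2$ extends to $g=\phi_{t-1}\mathbf{1}_{[0,M]}$.
For this function, both $g_{t-1}$ and $\|g\|_2^2$ equal the left-hand side $\sigma$ of~\eqref{eq:mass}.
We obtain $\sigma^2\leq2\sigma\sqrt{M/t}$, which proves~\eqref{eq:mass}.

For~\eqref{eq:far}, we use the bound $|L^d_s(x)|\leq\binom{s+d}{s}\e^{x/2}$, valid for $d,x\geq0$~\cite[22.14.13]{AS64}.
It gives $\phi_s(x)^2\leq\binom{s+d}{s}x^d/d!$, and therefore
\[
\int_0^M\sfK_{t,d}(x,x)\diff x\leq\binom{t+d}{d+1}\frac{M^{d+1}}{(d+1)!}\leq\frac{\big(M(t+d)\big)^{d+1}}{((d+1)!)^2} \, .
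\]

It remains to prove~\eqref{eq:sine}.
The Hilb-type formula~\cite[Theorem~8.22.4]{Sze75} states that
\[
\phi^0_s(x)=J_0\big(2\sqrt{(s+1/2)x}\big)+O\big((s+1)^{-3/4}\big)
\]
uniformly in $0<x\leq1$.
Recall that $|J_0|\leq1$ and $|J_0'(z)|\leq Cz^{-1/2}$, so that the derivative of $u\mapsto J_0(2\sqrt{ux})$ is $O(u^{-3/4})$ for $x\leq1$.
Comparing the sum that defines $\sfK_{n,0}$ with an integral, we obtain, uniformly in $x,y\in[0,1]$,
\[
\sfK_{n,0}(x,y)=\int_0^nJ_0(2\sqrt{ux})\,J_0(2\sqrt{uy})\diff u+O(n^{1/4}) \, .
\]
In the unfolded variables, and with $u=nv^2$, this reads as
\[
\widehat{\sfK}_n(\xi,\eta)=\pi^2\sqrt{\xi\eta}\int_0^1v\,J_0(\pi\xi v)\,J_0(\pi\eta v)\diff v+O(n^{-1/4})
\]
for $\xi,\eta\leq\frac2\pi\sqrt n$.
In this range, $n^{-1/4}\leq C(1+\xi\wedge\eta)^{-1/2}$.
We now insert the estimate $\sqrt{\pi z/2}\,J_0(z)=\cos(z-\pi/4)+O((1+z)^{-1})$, which holds for all $z\geq0$.
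Up to an error $O((1+\xi\wedge\eta)^{-1/2})$, the main term becomes
\[
2\int_0^1\cos\Big(\pi\xi v-\frac\pi4\Big)\cos\Big(\pi\eta v-\frac\pi4\Big)\diff v=\frac{\sin\pi(\xi-\eta)}{\pi(\xi-\eta)}+\int_0^1\sin\big(\pi(\xi+\eta)v\big)\diff v \, .
\]
The last integral is $O((1+\xi+\eta)^{-1})$, and~\eqref{eq:sine} follows. \qed

\end{document}
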